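\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,latexsym,geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\va}{\varepsilon}
\newcommand{\SL}{\mathcal S_\Lambda}
\newcommand{\loc}{{\rm loc}}
\def\pf{\noindent{\bf Proof.\quad}}
\newcommand{\qed}{\hfill$\Box$\medskip}

\begin{document}

\title{Energy identity of the Willmore flow at a finite singular time}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the Willmore flow of a closed surface in $\R^n$, for any genus, codimension and initial energy. At a finite singular time the surfaces converge to an integral varifold with square integrable second fundamental form. We prove that the Willmore energy and the curvature energy lost in this limit are exactly those of finitely many Willmore bubbles. The identity extends to forced flows with finite dissipation, and the proof uses no local energy inequality.
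\end{abstract}

\section{Introduction}

In \cite{WZ}, Wang and Zheng accounted for all the energy lost by a weakly convergent sequence of approximate biharmonic maps in dimension four, and applied this to the biharmonic map heat flow at time infinity. In a neck they treat the angular part of the energy by comparison with biharmonic functions, and the radial part by a Pohozaev identity. Here we bring this idea to another scale invariant flow of fourth order, the Willmore flow, and prove the energy identity at a \emph{finite} singular time.

Let $\Sigma$ be a closed connected surface and $f:\Sigma\to\R^n$, $n\ge3$, a smooth immersion. Denote by $\mu$ its area measure, by $A$ its second fundamental form, by $H={\rm tr}A=\Delta f$ its mean curvature vector, and by $A^\circ$ the trace free part of $A$. For $U\subset\R^n$, an integral over $U$ means the integral over $f^{-1}(U)$. The Willmore energy and the curvature energy are
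$$
W(f)=\frac14\int|H|^2d\mu,\qquad E(f)=\int|A|^2d\mu=4W(f)-4\pi\chi(\Sigma).
$$
The $L^2$-gradient of $2W$ is the normal field
$$
\tau(f)=\Delta^\perp H+\sum_{a,c}\langle A^\circ_{ac},H\rangle A^\circ_{ac},
$$
and $f$ is a Willmore immersion if $\tau(f)=0$. We work with the following class of evolutions.

\begin{definition}\label{def}
Let $T<\infty$. A smooth family of immersions $f_t:\Sigma\to\R^n$, $0\le t<T$, is an approximate Willmore flow if $\partial_tf=-\tau(f)+h$ for a normal field $h$, and
\begin{equation}\label{bound}
\Lambda:=\sup_tE(f_t)<\infty,\qquad \int_0^T\!\!\int\big(|\partial_tf|^2+|h|^2\big)\,d\mu_t\,dt<\infty .
\end{equation}
\end{definition}

Two kinds of limits will occur. The first is a varifold. Let $G\subset\R^{n\times n}$ be the set of orthogonal projections onto $2$-planes. An immersion $f$ with tangent projection $P$ defines the Radon measure $V(\phi)=\int\phi(f,P)\,d\mu$ on $\R^n\times G$. With $\{{\bf e}_i\}$ the standard basis and repeated indices summed, put
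$$
A_{ij}^l=\langle A(P{\bf e}_i,P{\bf e}_j),{\bf e}_l\rangle,\qquad B_{ijl}=A_{ij}^l+A_{il}^j,\qquad H^l=A^l_{ii}.
$$
Then $B_{ijl}$ is the derivative of $P_{jl}$ along $P{\bf e}_i$, and $|B|^2=2|A|^2$. The divergence theorem gives
\begin{equation}\label{hutch}
\int\Big(P_{ij}\,\partial_{x_j}\phi+B_{ijl}\,\partial_{P_{jl}}\phi+H^i\phi\Big)\,dV=0,
\qquad \phi\in C^1_c(\R^n\times\R^{n\times n}),\quad 1\le i\le n.
\end{equation}
Following Hutchinson \cite{Hu}, an integral $2$-varifold $V$ has second fundamental form $A\in L^2(V)$ if $A_{ij}^l$ is symmetric and tangential in $i,j$, is normal in $l$, and satisfies (\ref{hutch}). Such an $A$ is unique \cite[\S5.2]{Hu}, and we set $E(V)=\int|A|^2dV$ and $W(V)=\frac14\int|H|^2dV$.

The second kind of limit is a bubble. Let $U\subset\R^n$ be open. Immersions $f_k:\Sigma_k\to\R^n$ converge in $C^2_\loc(U)$ to a proper immersion $\omega:\Sigma_\omega\to U$ if there are open sets $\Omega_k$ exhausting $\Sigma_\omega$ and embeddings $\psi_k:\Omega_k\to\Sigma_k$ with two properties: $f_k\circ\psi_k\to\omega$ in $C^2_\loc$, and for each compact $K\subset U$ there is a compact $K'$ with $f_k^{-1}(K)\subset\psi_k(K')$ for large $k$. We allow $\Sigma_\omega$ to be disconnected or empty. A \emph{bubble} of $\{f_k\}$ is a triple $(x_k,r_k,\omega)$ such that
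$$
r_k^{-1}(f_k-x_k)\to\omega\quad\hbox{in }C^2_\loc(\R^n\setminus S)
$$
for a finite set $S$, where $\omega$ is a smooth Willmore immersion with $0<E(\omega)<\infty$. A family of bubbles $(x_k^j,r_k^j,\omega_j)$ is \emph{separated} if
$$
\frac{r_k^i}{r_k^j}+\frac{r_k^j}{r_k^i}+\frac{|x_k^i-x_k^j|}{r_k^i+r_k^j}\to\infty\qquad\hbox{for }i\ne j.
$$

For sequences of Willmore surfaces, the energy identity was proved by Bernard--Rivi\`ere \cite{BR} when the conformal class stays bounded. Laurain--Rivi\`ere \cite{LR} allowed the conformal class to degenerate under a condition on a residue, and Martino \cite{Ma} did so in $\R^3$ under a bound on the Morse index. Li--Yin--Zhou \cite{LYZ} computed the energy of a single neck from its residue, and exhibited Willmore annuli for which it does not vanish. These results concern solutions of the stationary equation, and their extra hypotheses are not available along a flow.

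Our main result is the following. We write $V_t$ for the varifold of $f_t$.

\begin{theorem}\label{main}
Let $f$ be an approximate Willmore flow on $[0,T)$.\\
(i) As $t\uparrow T$, $V_t$ converges to an integral varifold $V_T$, possibly zero, with second fundamental form in $L^2$.\\
(ii) Let $t_k\uparrow T$ be any sequence with
\begin{equation}\label{good}
(T-t_k)\int|\tau(f_{t_k})|^2d\mu_{t_k}\to0 .
\end{equation}
Then a subsequence of $\{f_{t_k}\}$ has a separated family of bubbles $(x_k^j,r_k^j,\omega_j)$, $1\le j\le J$, with $0\le J<\infty$ and $r_k^j=O((T-t_k)^{1/4})$, such that
\begin{equation}\label{identity}
\lim_{k\to\infty}E(f_{t_k})=E(V_T)+\sum_{j=1}^JE(\omega_j),\qquad
\lim_{k\to\infty}W(f_{t_k})=W(V_T)+\sum_{j=1}^JW(\omega_j).
\end{equation}
(iii) If $x_k^j\to x^j\in\R^n\cup\{\infty\}$ for each $j$, then for every continuous function $\zeta$ on $\R^n\cup\{\infty\}$,
$$
\lim_{k\to\infty}\int\zeta|A|^2d\mu_{t_k}=\int\zeta|A|^2dV_T+\sum_{j=1}^J\zeta(x^j)E(\omega_j),
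$$
and likewise with $\frac14|H|^2$ and $W$ in place of $|A|^2$ and $E$.
\end{theorem}

Most times are admissible in (\ref{good}). Indeed, for $\delta>0$ the set of $s\in(t,T)$ with $(T-s)\|\tau(f_s)\|_{L^2}^2>\delta$ has measure at most $\delta^{-1}(T-t)\int_t^T\|\tau\|_{L^2}^2=o(T-t)$.

The principal application is to the Willmore flow
\begin{equation}\label{flow}
\partial_tf=-\tau(f),\qquad\hbox{for which}\qquad \frac{d}{dt}E(f_t)=4\frac{d}{dt}W(f_t)=-2\int|\tau|^2d\mu_t .
\end{equation}
We recall what is known about its singularities. Kuwert--Sch\"atzle showed that a finite time singularity requires concentration of curvature \cite{KS2}, that a suitable blow up is a nontrivial Willmore surface \cite{KS1}, and that spheres in $\R^3$ with $W\le8\pi$ become round \cite{KS3}. Blow ups were studied further by Chill--Fa\v sangov\'a--Sch\"atzle \cite{CFS} and Lamm--Nguyen \cite{LN}. Blatt \cite{Bl} found flows that degenerate in finite or infinite time, and the computations of Mayer--Simonett \cite{MS} indicate pinching in finite time. Palmurella--Rivi\`ere \cite{PR} introduced a parametric framework with energy quantization for the flow as one of its goals. These works do not determine how much energy is lost at a singular time. For the harmonic map flow on surfaces, this question was answered by Qing \cite{Q}, Ding--Tian \cite{DT} and Lin--Wang \cite{LW}. For (\ref{flow}) we obtain

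\begin{theorem}\label{app}
Let $f$ be a Willmore flow of a closed surface in $\R^n$, with maximal time $T$.\\
(i) If $T<\infty$, then $V_t\to V_T$ as in Theorem \ref{main}, and for some $t_k\uparrow T$ there is a separated family of $J\ge1$ bubbles of $\{f_{t_k}\}$ with
$$
\lim_{t\uparrow T}W(f_t)=W(V_T)+\sum_{j=1}^JW(\omega_j),\qquad
\lim_{t\uparrow T}E(f_t)=E(V_T)+\sum_{j=1}^JE(\omega_j).
$$
Moreover $\sum_jE(\omega_j)\ge\va_0$ for a constant $\va_0=\va_0(n)>0$.\\
(ii) If $T=\infty$, both identities hold for some $t_k\uparrow\infty$ with the terms $W(V_T)$, $E(V_T)$ omitted. In this case the scales of the bubbles need not tend to zero.
\end{theorem}

Thus $W$ is continuous at a finite singular time exactly when all the bubbles are minimal surfaces. Theorem \ref{main} also covers the gradient flow of $2W+\lambda\,{\rm Area}$, $\lambda>0$, where $h=\lambda H$. Finite time singularities of that flow were found by McCoy--Wheeler \cite{MW}.

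The proof has three parts, of which the first two follow the scheme of \cite{WZ}, itself based on \cite{DT,HM}. First, we compare each sheet of a neck with a biharmonic function and discard all modes that decay away from the ends. One slow mode survives. It has the form $y\log|y|$, and is the carrier of neck energy identified in \cite{LYZ}. Second, we apply the Pohozaev identity for dilations, whose flux is the residue $c_0$ of \cite{LR}, to all sheets in an ambient annulus at once. Each slow mode contributes with the same sign, so all of them vanish. This accounts for the curvature near concentration points up to the parabolic scale $(T-t)^{1/4}$.

The third part is specific to finite time, and shows that the remaining curvature survives in $V_T$. For harmonic maps this follows from a local energy inequality. For (\ref{flow}) the local energy flux contains $|\partial_tf|(|\nabla H|+|A|^2)$, which is not controlled where curvature concentrates, so we cannot prevent small bubbles from travelling across the surface. We show instead that in a parabolic ball with small curvature at time $t$, the positions and tangent planes at times $t$ and $T$ agree up to an error much smaller than that curvature. Then (\ref{hutch}) recovers the second fundamental form from these data. We do not know whether the decomposition holds along every sequence of times, or whether the bubbles depend on the sequence.

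Section 2 contains the local estimates. In \S3 we construct $V_T$ and prove the inequality ``$\ge$'' in (\ref{identity}). Necks are treated in \S4. In \S5 we compare the times $t$ and $T$, and finish the proofs of both theorems.

\section{Local estimates for almost Willmore surfaces}

Let $\SL$ be the class of smooth immersions of closed connected surfaces with $E\le\Lambda$. It is invariant under translations and dilations, and $\|\tau(\lambda f)\|_{L^2}=\lambda^{-2}\|\tau(f)\|_{L^2}$. Balls without a specified center are centered at $0$. By Simon's monotonicity formula and diameter estimate \cite[\S1]{Si}, there is $m_0=m_0(n,\Lambda)\ge1$ such that for $f\in\SL$, $x\in\R^n$ and $r>0$,
\begin{equation}\label{simon}
\mu(B_r(x))\le m_0\pi r^2,\qquad \int\frac{|(f-x)^\perp|^2}{|f-x|^4}\,d\mu\le m_0,\qquad ({\rm diam}f(\Sigma))^2\le m_0\,\mu(\Sigma).
\end{equation}
Differentiating $\frac12\int|\Delta f|^2d\mu$ in the direction $\phi:\Sigma\to\R^n$ gives, in an orthonormal tangent frame $\{e_a\}$,
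\begin{equation}\label{first}
\int\langle\tau,\phi\rangle\,d\mu=\int\Big(\langle H,\Delta\phi\rangle-2\langle H,A_{ac}\rangle\langle\nabla_a\phi,e_c\rangle+\frac12|H|^2\langle\nabla_a\phi,e_a\rangle\Big)d\mu .
\end{equation}
We begin with graphs.

\begin{lemma}\label{graph}
Let $D'\Subset D\subset\R^2$ be discs.\\
(i) If $w\in C^\infty(D,\R^{n-2})$ has $|Dw|+|D^2w|\le K$, and $\tau$ is the Willmore operator of its graph, then
$$
\|D^2w\|_{C^{1/2}(D')}\le C(n,K,D,D')\big(\|D^2w\|_{L^2(D)}+\|\tau\|_{L^2(D)}\big).
$$
(ii) If $\va_k\to0$, $\|w_k\|_{C^2(D)}\le C\va_k$ and $\|\tau_k\|_{L^2(D)}=o(\va_k)$, then a subsequence of $w_k/\va_k$ converges in $C^2_\loc(D)$ to a biharmonic function.
\end{lemma}

\pf Write $H=(H',H'')\in\R^2\times\R^{n-2}$ and $g_{ac}=\delta_{ac}+w_a\cdot w_c$. We have
\begin{equation}\label{system}
\Delta_gH=\tau-{\rm div}_gQ,\quad |Q|\le C|D^2w|^2,\qquad g^{ac}w_{ac}=H''-(Dw)H'.
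\end{equation}
The first equation is (\ref{first}), with $Q_a=2\langle H,A_{ac}\rangle e_c-\frac12|H|^2e_a$. The second holds because the linear map $(y,z)\mapsto z-(Dw)y$ annihilates tangent vectors. The coefficients are Lipschitz and uniformly elliptic, and $|H|+|Q|\le C|D^2w|$.

Put $\delta=\|D^2w\|_{L^2}+\|\tau\|_{L^2}$, and choose an affine $\ell$ with $\|w-\ell\|_{L^2}\le C\delta$. We apply interior estimates alternately to $H$ and to $w-\ell$, on shrinking discs. They give in turn
$$
\|H\|_{W^{1,2}}\le C\delta,\qquad\|D^2w\|_{L^4}\le C\delta,\qquad\|H\|_{W^{1,4}}\le C\delta,\qquad\|D^2w\|_{C^{1/2}}\le C\delta,
$$
using $W^{1,2}\subset L^4$, $L^2\subset W^{-1,4}$ and $W^{1,4}\subset C^{1/2}$. This proves (i).

In (ii), it follows that $w_k/\va_k\to w$ in $C^2_\loc$ along a subsequence. Then $H_k/\va_k\to(0,\Delta w)$ and $Q_k/\va_k\to0$, while $g_k$ tends to the flat metric in $C^1$. By (\ref{system}), $\Delta w$ is harmonic. \qed

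The next lemma is a form of the curvature estimate in \cite[\S2]{KS1}. We include the usual point picking proof.

\begin{lemma}\label{eps}
There are $\va_0,C>0$, depending only on $n$, with the following property. If $f$ is a smooth immersion, $f^{-1}(\overline B_r)$ is compact, and $\delta^2:=\int_{B_r}(|A|^2+r^4|\tau|^2)d\mu\le\va_0$, then $|A|\le C\delta/r$ on $f^{-1}(B_{r/2})$.
\end{lemma}

\pf Assume $r=1$, and let $p$ maximize $(1-|f|)|A|$ on $f^{-1}(\overline B_1)$. Suppose that the maximum is at least $2$, and dilate by $|A(p)|\ge2$. Then $|A(p)|=1$, and $|A|\le2$ in the unit ball about $f(p)$. So a neighborhood of $p$ is a graph over a disc of fixed size, with a fixed $C^2$ bound. Lemma \ref{graph} gives $1\le C\delta$, which is false if $\va_0$ is small. Hence $|A|\le8$ on $f^{-1}(B_{3/4})$, and Lemma \ref{graph} now applies at each point of $f^{-1}(B_{1/2})$. \qed

\begin{lemma}\label{compact}
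Let $U\subset\R^n$ be open, $f_k\in\SL$ and $\|\tau(f_k)\|_{L^2(U)}\to0$. Suppose that the measures $|A_k|^2\mu_k$, pushed forward to $U$, converge weakly to $\nu$. Let $S$ be the finite set of points $x$ with $\nu(\{x\})\ge\va_0$. Then a subsequence converges in $C^2_\loc(U\setminus S)$ to a smooth Willmore immersion $\omega$, and
$$
\nu(U)=E(\omega)+\sum_{x\in S}\nu(\{x\}).
$$
If $U=\R^n$ and $\nu\ne0$, then $\nu(\R^n)\ge\va_0$.
\end{lemma}

\pf On compact subsets of $U\setminus S$, the area and $|A_k|$ are bounded, by (\ref{simon}) and Lemma \ref{eps}. By Lemma \ref{graph}, the local graph representations are bounded in $C^{2,1/2}$. Langer's compactness theorem \cite{La}, in its local version for proper immersions \cite{Br}, gives a $C^1_\loc$ limit $\omega$, and the graph bounds improve the convergence to $C^2_\loc$. The limit graphs solve (\ref{system}) with $\tau=0$, so they are smooth by Schauder theory. The formula for $\nu(U)$ follows.

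If $U=\R^n$ and $\nu(\R^n)<\va_0$, then $S=\emptyset$. Applying Lemma \ref{eps} to $\omega$ with $r\to\infty$ shows that $\omega$ is flat, so $\nu=0$. \qed

\section{The limit surface and the energy inequality}

We use the following standard fact \cite[\S4.4]{Hu}. Suppose that Radon measures $m_k$ converge weakly to $m$, and that vector valued functions $b_k$ are locally bounded in $L^2(m_k)$. Then along a subsequence $b_km_k\rightharpoonup bm$ for some $b\in L^2_\loc(m)$, and
\begin{equation}\label{lsc}
\int q(b)\,dm\le\liminf_{k\to\infty}\int q(b_k)\,dm_k
\end{equation}
for every nonnegative quadratic form $q$ with continuous coefficients. When this is applied to immersions, a function on $\Sigma$ is first averaged over the preimages of $(x,P)$, which can only decrease the right side.

\begin{lemma}\label{transport}
Let $f_t$ be a smooth family of immersions of $\Sigma$ with normal velocity, and let $\phi\in C^2_c(\R^n\times\R^{n\times n})$. Then
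$$
\Big|\frac d{dt}V_t(\phi)\Big|\le C(n)\int|\partial_tf|\Big(|D_x\phi|+|PD_xD_P\phi|+|A|\big(|\phi|+|D_P\phi|+|D_P^2\phi|\big)\Big)d\mu_t ,
$$
where $PD_x$ denotes differentiation in $x$ along the plane $P$.
\end{lemma}

\pf Put $u=\partial_tf$. Then $\partial_t\,d\mu=-\langle H,u\rangle d\mu$ and
$$
\partial_tP=(\nabla_au)^\perp\otimes e_a+e_a\otimes(\nabla_au)^\perp .
$$
With $Y=(I-P)(D_P\phi+D_P\phi^T)P$, this gives
$$
\frac d{dt}V_t(\phi)=\int\Big(\langle D_x\phi,u\rangle-\phi\langle H,u\rangle+\langle Ye_a,\nabla_au\rangle\Big)d\mu_t .
$$
Each row of $Y$ is a tangent vector field, so we may integrate the last term by parts. It remains to note that $|\nabla Y|\le C\big(|PD_xD_P\phi|+|A||D_P\phi|+|A||D^2_P\phi|\big)$. \qed

\noindent{\bf Proof of Theorem \ref{main} (i).}
By Lemma \ref{transport} and (\ref{simon}), $|\frac d{dt}V_t(\phi)|\le C(\phi,\Lambda)\|\partial_tf\|_{L^2}$, which is integrable on $[0,T)$. The measures $V_t$ are locally uniformly bounded, so they converge to some $V_T$. Their first variations are locally uniformly bounded too, and $V_T$ is integral by Allard's compactness theorem \cite{Al}.

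By (\ref{lsc}), every sequence of times tending to $T$ has a subsequence along which $A_tV_t\rightharpoonup A_TV_T$ with $A_T\in L^2(V_T)$. The identity (\ref{hutch}) and the algebraic conditions on $A$ are linear in $A$, and pass to the limit. So $A_T$ is the second fundamental form of $V_T$. By its uniqueness, $A_tV_t\rightharpoonup A_TV_T$ as $t\uparrow T$. \qed

In the next lemma, $q(A)$ stands for either of the two terms in $|A|^2=\frac12|H|^2+|A^\circ|^2$.

\begin{lemma}\label{lower}
Let $(x_k^j,r_k^j,\omega_j)$, $1\le j\le J$, be a separated family of bubbles of $f_k\in\SL$.\\
(i) We have $\liminf_k\int q(A_k)d\mu_k\ge\sum_j\int q(A_{\omega_j})d\mu_{\omega_j}$.\\
(ii) Suppose that $f_k=f_{t_k}$ for an approximate Willmore flow, with $t_k\uparrow T$, $r_k^j\to0$ and $x_k^j\to x^j$. Then for continuous $\zeta\ge0$ on $\R^n\cup\{\infty\}$,
$$
\liminf_{k\to\infty}\int\zeta\,q(A_k)d\mu_k\ge\int\zeta\,q(A_T)dV_T+\sum_j\zeta(x^j)\int q(A_{\omega_j})d\mu_{\omega_j}.
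$$
\end{lemma}

\pf Let $S_j$ be the exceptional set of $\omega_j$. Fix compact sets $K_j\subset\R^n\setminus S_j$, and put $K_{k,j}=x_k^j+r_k^jK_j$. We claim that these sets are disjoint for large $k$. Suppose that $K_{k,i}$ meets $K_{k,j}$ along a subsequence, with $r_k^i\le r_k^j$. Separation forces $r_k^i/r_k^j\to0$, and $(x_k^i-x_k^j)/r_k^j$ accumulates at a point of $K_j$. Near that point the curvature of $(f_k-x_k^j)/r_k^j$ is bounded. So $\omega_i$ is flat, a contradiction.

Integrating over the sets $K_{k,j}$ and letting $K_j$ exhaust $\R^n\setminus S_j$ proves (i). In (ii), the area in $\bigcup_jK_{k,j}$ tends to zero by (\ref{simon}). Removing this part changes neither the limit of $V_{t_k}$ nor, by H\"older's inequality, that of $A_kV_{t_k}$. We apply (\ref{lsc}) to the remaining part and argue as in (i). \qed

Lemma \ref{lower} gives ``$\ge$'' in (\ref{identity}) for any separated family at vanishing scales. The next two sections produce a family for which ``$\le$'' holds.

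\section{No loss of curvature in the neck region}

For $f\in\SL$ and $j\in\mathbb Z$, define the excess
$$
\mathcal E(j)=\int_{\{e^{j-1}\le|x|\le e^{j+1}\}}\Big(|A|^2+\frac{|f^\perp|^2}{|f|^4}\Big)d\mu .
$$
The integral includes every sheet of $f$ in the annulus. By (\ref{simon}),
\begin{equation}\label{sum}
\sum_{j\in\mathbb Z}\mathcal E(j)\le C(n,\Lambda).
\end{equation}

\begin{lemma}\label{neck}
Let $\alpha=1/m_0$. There are $\delta_0,C_0>0$, depending on $n$ and $\Lambda$, with the following property. If $f\in\SL$, $e^{2j^+}\|\tau(f)\|_{L^2}\le1$, and $\mathcal E(j)\le\delta_0$ for $j^-\le j\le j^+$, then
$$
\mathcal E(j)\le C_0\,\beta(j),\qquad\beta(j):=e^{-\alpha(j-j^-)}+e^{-\alpha(j^+-j)},\qquad j^-\le j\le j^+ .
$$
\end{lemma}

\pf We use the standard device of blowing up at a weighted maximum. If the lemma fails, there are $f_k$ and $j_k^\pm$ that satisfy the hypotheses with $\delta_0=1/k$, and for which $M_k=\max_j\mathcal E_k(j)/\beta_k(j)\to\infty$. After a dilation, the maximum is attained at $j=0$. Put $\va_k^2=\mathcal E_k(0)=M_k\beta_k(0)$. Then $\va_k\to0$ and $\beta_k(0)=o(\va_k^2)$. In particular $j_k^\pm\to\pm\infty$, and
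\begin{equation}\label{growth}
\mathcal E_k(j)\le e^{\alpha|j|}\va_k^2\quad(j_k^-\le j\le j_k^+),\qquad
\|\tau(f_k)\|_{L^2}\le e^{-2j_k^+}\le\beta_k(0)=o(\va_k^2).
\end{equation}

\noindent{\bf Step 1}. {\it Approximation by biharmonic functions}.
By Lemma \ref{compact}, a subsequence converges in $C^2_\loc(\R^n\setminus\{0\})$ to an immersion $\omega$ with $A=0$ and $\omega^\perp=0$. Since $\omega$ is proper, its $i$-th component is an $m_i$-fold covering of $L_i\setminus\{0\}$, where $L_i$ is a plane through $0$. By (\ref{simon}), $\sum_im_i\le m_0$. On the covering we use polar coordinates $r=e^s$ and $\theta\in\R/2\pi m_i\mathbb Z$.

Fix a point of the $i$-th component. Let $L_{k,i}$ be the linear plane parallel to the tangent plane of $f_k$ at the corresponding point, and identify it with $L_i$ by rotations tending to the identity. Over compact subsets of the covering, the $i$-th sheet of $f_k$ is the graph of a function $w_{k,i}$ with values in $L_{k,i}^\perp$. On such sets Lemma \ref{eps} and (\ref{growth}) give $|D^2w_{k,i}|\le C\va_k$. Since $Dw_{k,i}$ vanishes at one point, also $|Dw_{k,i}|\le C\va_k$. Finally, $|w_{k,i}-r\partial_rw_{k,i}|\le C|f_k^\perp|$, so (\ref{growth}) gives $|w_{k,i}|\le C\va_k$, first in $L^2$ and then pointwise.

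By Lemma \ref{graph}, we may assume that $w_{k,i}/\va_k\to w_i$ in $C^2_\loc$, with $w_i$ biharmonic on the whole covering. On the $i$-th sheet, locally uniformly,
\begin{equation}\label{lin}
A_k/\va_k\to D^2w_i,\qquad H_k/\va_k\to\Delta w_i,\qquad f_k^\perp/\va_k\to w_i-r\partial_rw_i .
\end{equation}
Consequently
\begin{equation}\label{limex}
\sum_i\int_{\{|s-j|\le1\}}\Big(|D^2w_i|^2+\frac{|w_i-r\partial_rw_i|^2}{r^4}\Big)r\,dr\,d\theta\le e^{\alpha|j|}\qquad(j\in\mathbb Z),
\end{equation}
with equality for $j=0$.

\medskip
\noindent{\bf Step 2}. {\it Elimination of all but one angular mode}.
Write $w_i=e^sv_i(s,\theta)$. The equation $\Delta^2w_i=0$ becomes
$$
\big((\partial_s-1)^2+\partial_\theta^2\big)\big((\partial_s+1)^2+\partial_\theta^2\big)v_i=0,
$$
and (\ref{limex}) gives $\int_{\{|s-j|\le1\}}|\partial_sv_i|^2ds\,d\theta\le e^{\alpha|j|}$. The Fourier coefficient of $v_i$ with frequency $l\in m_i^{-1}\mathbb Z$ is an exponential polynomial in $s$, with exponents $\pm1\pm l$. A nonzero exponent has modulus at least $1/m_i\ge\alpha$, so it violates the growth bound at one end. The exponent $0$ occurs only for $|l|=1$, and is then a double root. Hence
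\begin{equation}\label{slow}
w_i=r\,c_i(\theta)+r\log r\;d_i(\theta),
\end{equation}
where $c_i$ and $d_i$ are combinations of $\cos\theta$ and $\sin\theta$ with coefficients in $L_i^\perp$. The first term is a linear function, and
\begin{equation}\label{slow2}
\Delta w_i=\frac{2d_i}r,\qquad\partial_r^2w_i=\frac{d_i}r,\qquad w_i-r\partial_rw_i=-r\,d_i .
\end{equation}

\noindent{\bf Step 3}. {\it Control of the radial drift by the Pohozaev identity}.
Take $\phi=\xi f$ in (\ref{first}), where $\xi\in C^\infty(\Sigma)$. The terms in which $\xi$ is not differentiated add up to $(1-2+1)\xi|H|^2=0$. With $f^\top$ the tangential part of $f$, what remains is
\begin{equation}\label{poho}
\int\xi\langle\tau,f\rangle d\mu=\int\Big(\langle H,f^\perp\rangle\Delta\xi-2\langle H,A(\nabla\xi,f^\top)\rangle+\frac12|H|^2\langle\nabla\xi,f^\top\rangle\Big)d\mu .
\end{equation}
We apply this to $f_k$ with $\xi=\psi(\log|f_k|)$, where $\psi$ is smooth, $\psi=1$ on $(-\infty,-1]$, and $\psi=0$ on $[1,\infty)$. By (\ref{simon}) and (\ref{growth}), the left side is $o(\va_k^2)$. The integrand on the right is supported in $\{e^{-1}\le|x|\le e\}$. There, on each sheet,
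$$
\Delta\xi\to r^{-2}\psi''(s),\qquad\nabla\xi\to r^{-1}\psi'(s)\partial_r,\qquad f_k^\top\to r\partial_r .
$$
Divide (\ref{poho}) by $\va_k^2$, and use (\ref{lin}) and (\ref{slow2}). Since $\int\psi''=0$ and $\int\psi'=-1$, we obtain
$$
0=\sum_i\int_0^{2\pi m_i}\!\!\int_{-1}^1\big(-2\psi''-4\psi'+2\psi'\big)|d_i|^2\,ds\,d\theta=2\sum_i\int_0^{2\pi m_i}|d_i|^2d\theta .
$$
So every $d_i$ vanishes, and every $w_i$ is linear by (\ref{slow}). This contradicts the equality in (\ref{limex}) for $j=0$. \qed

We now extract the bubbles, by the usual induction on the concentrated energy.

\begin{lemma}\label{tree}
Let $f_k\in\SL$, $\|\tau(f_k)\|_{L^2}\to0$, and $|A_k|^2\mu_k\rightharpoonup\nu$ on $\R^n$. Then a subsequence has a finite separated family of bubbles, with bounded centers and scales, such that $\nu(\R^n)=\sum_jE(\omega_j)$.
\end{lemma}

\pf Let $\omega$ and $S$ be given by Lemma \ref{compact}. If $\omega$ is not flat, then $(0,1,\omega)$ is a bubble. So it suffices to prove the following claim: for each $x_*\in S$, the mass $\nu(\{x_*\})$ is the total energy of a finite separated family of bubbles, with centers tending to $x_*$ and scales tending to $0$. We prove it, for all sequences as in the lemma, by induction on the integer $N$ for which $\nu(\{x_*\})<N\va_0/2$. For $N\le2$ there is nothing to prove.

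Choose $\delta>0$ with $\nu(\overline B_{2\delta}(x_*)\setminus\{x_*\})<\va_0/2$. Among closed balls with center in $\overline B_\delta(x_*)$ and curvature energy at least $\va_0/2$, let $\overline B_{\lambda_k}(x_k)$ have the least radius. Then $\lambda_k\to0$ and $x_k\to x_*$.

Let $\mathcal E_k$ be the excess of $f_k-x_k$. By (\ref{sum}), the number of $j$ with $\mathcal E_k(j)>\delta_0$ is bounded. After passing to a subsequence, we find integers
$$
0=j_k^0>j_k^1>\dots>j_k^p,\qquad j_k^{i-1}-j_k^i\to\infty,
$$
such that each $j\le0$ with $\mathcal E_k(j)>\delta_0$ is within a fixed distance of some $j_k^i$. Put $r_k^i=e^{j_k^i}$ and $r_k^{p+1}=0$. Apply Lemma \ref{neck} between consecutive scales, letting $j^-\to-\infty$ below the last one, and sum over $j$. For large $R$ this gives
$$
\limsup_{k\to\infty}\int_{B_{r_k^i/R}(x_k)\setminus B_{Rr_k^{i+1}}(x_k)}|A_k|^2d\mu_k\le CR^{-\alpha},\qquad0\le i\le p .
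$$
For $1\le i\le p$, apply Lemma \ref{compact} to $(f_k-x_k)/r_k^i$, and call the resulting objects $\nu^i$, $S^i$ and $\omega^i$. Letting $k\to\infty$ and then $R\to\infty$, we find
\begin{equation}\label{split}
\nu(\{x_*\})=\sum_{i=1}^p\nu^i(\R^n\setminus\{0\})=\sum_{i=1}^p\Big(E(\omega^i)+\sum_{y\in S^i\setminus\{0\}}\nu^i(\{y\})\Big).
\end{equation}

Let $y\in S^i\setminus\{0\}$. There are balls with centers $x_k+r_k^iy$ and radii $o(r_k^i)$ whose curvature energy tends to $\nu^i(\{y\})\ge\va_0$. By minimality, $\lambda_k=o(r_k^i)$. So these balls are disjoint from $\overline B_{\lambda_k}(x_k)$, and
$$
\nu^i(\{y\})\le\nu(\{x_*\})-\va_0/2 .
$$
The induction hypothesis therefore applies to each atom in (\ref{split}). We add the nonflat triples $(x_k,r_k^i,\omega^i)$ to the bubbles it provides. A bubble coming from $y\in S^i\setminus\{0\}$ has scale $o(r_k^i)$ and center $x_k+r_k^i(y+o(1))$. Hence the whole family is separated. \qed

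\section{No loss of curvature above the parabolic scale}

For an approximate Willmore flow on $[0,1)$ and a Borel set $U\subset\R^n$, put
$$
\mathcal D(U)=\int_U|\tau(f_0)|^2d\mu_0+\int_0^1\!\!\int_U\big(|\partial_tf|^2+|A||\partial_tf|\big)\,d\mu_t\,dt .
$$
Fix $\zeta\in C_c(B_1)$, $0\le\zeta\le1$, whose translates by the lattice $\Gamma=n^{-1}\mathbb Z^n$ add up to $1$. The following lemma is our substitute for a local energy inequality. It assumes small curvature only at time $0$, so bubbles may pass through the ball later.

\begin{lemma}\label{compare}
For each $\eta>0$ there are $\va_1,C_1>0$, depending on $n,\Lambda,\zeta,\eta$, with the following property. If $f$ is an approximate Willmore flow on $[0,1)$ with $E(f_t)\le\Lambda$ and $\int_{B_3}|A|^2d\mu_0\le\va_1$, then
$$
\int\zeta|A|^2d\mu_0\le\int\zeta|A|^2dV_1+\eta\int_{B_3}|A|^2d\mu_0+C_1\mathcal D(B_3).
$$
\end{lemma}

\pf Suppose that for some $\eta$ there are flows $f_k$ that violate the conclusion with $\va_1=1/k$ and $C_1=k$. Put $\va_k^2=\int_{B_3}|A|^2d\mu_{k,0}$. Then $0<\va_k\to0$, $\mathcal D_k(B_3)=o(\va_k^2)$, and
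\begin{equation}\label{contra}
\va_k^{-2}\int\zeta|A|^2dV_{k,1}+\eta\le\va_k^{-2}\int\zeta|A|^2d\mu_{k,0}\le1 .
\end{equation}
We perform an anisotropic blow up, as in the regularity theory of varifolds \cite{Al}, but applied to positions and tangent planes together. We pass to subsequences freely.

\medskip
\noindent{\bf Step 1}. {\it The sheets at time $0$}.
By Lemma \ref{compact}, $f_{k,0}$ converges in $C^2_\loc(B_3)$ to a proper flat immersion. Its components are plane discs, and finitely many of them, say $N$, meet $\overline B_1$. So the part of $f_{k,0}$ in $\overline B_1$ lies in $N$ disjoint sheets, each converging to the part of one of these discs in $B_{5/2}$. On the sheets $|A|\le C\va_k$, by Lemma \ref{eps}.

Let $L_{k,i}$ be an affine tangent plane of the $i$-th sheet. All other affine tangent planes of this sheet are within $C\va_k$ of it, for a fixed Riemannian distance $d$ on the space of affine planes. We may assume that each ratio $d(L_{k,i},L_{k,j})/\va_k$ is bounded or tends to infinity. Boundedness divides the sheets into equivalence classes.

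Fix a class $I$, and let $L_k$ be one of its planes. Use orthonormal coordinates $x=(y,z)\in\R^2\times\R^{n-2}$ in which $L_k=\{z=0\}$. We may assume that these coordinate systems converge. In the limit coordinates put
$$
D=\{y:(y,0)\in B_2\},\qquad D_0=\{y:\zeta(y,0)>0\}.
$$
Over the disc $D$, the sheets $i\in I$ are graphs of functions $w_{k,i}$ with $\|w_{k,i}\|_{C^2}\le C\va_k$. By Lemma \ref{graph}, $w_{k,i}/\va_k\to w_i$ in $C^2_\loc(D)$, with $w_i$ biharmonic. Doing this for every class, we get
\begin{equation}\label{time0}
\va_k^{-2}\int\zeta|A|^2d\mu_{k,0}\to\sum_I\sum_{i\in I}\int_{D_0}\zeta(y,0)|D^2w_i|^2dy,
\end{equation}
where the coordinates and $D_0$ depend on $I$.

\medskip
\noindent{\bf Step 2}. {\it The times $0$ and $1$ have the same blow up}.
Let $\Pi$ be the projection onto the $y$-plane. Define $X=D_0\times\R^{n-2}\times\R^{n\times n}$, with points $(y,z,p)$, and
$$
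\Phi_k(x,P)=\Big(y,\ \frac z{\va_k},\ \frac{P-\Pi}{\va_k}\Big).
$$
Let $m_k^t$ be the restriction to $X$ of the image of $V_{k,t}$ under $\Phi_k$.

If $K\subset X$ is compact and $k$ is large, then $\zeta\ge c_K>0$ on $\Phi_k^{-1}(K)$. Moreover, for $(x,P)$ in this set, the affine plane through $x$ parallel to $P$ is within $C_K\va_k$ of $L_k$. This has two consequences for large $k$: sheets of other classes do not meet $\Phi_k^{-1}(K)$, and sets of this form belonging to different classes are disjoint. Hence $m_k^0\rightharpoonup m$, where
$$
m(\varphi)=\sum_{i\in I}\int_{D_0}\varphi\big(y,w_i(y),p_i(y)\big)dy,\qquad
p_i=\begin{pmatrix}0&Dw_i^T\\ Dw_i&0\end{pmatrix}.
$$

Let $\varphi\in C_c^2(X)$ and $\phi=\varphi\circ\Phi_k$. On the support of $\phi$ we have $|P-\Pi|\le C\va_k$, so the derivative of $z/\va_k$ along $P$ is bounded. Therefore
$$
|D_x\phi|+|PD_xD_P\phi|\le C\va_k^{-1},\qquad|\phi|+|D_P\phi|+|D_P^2\phi|\le C\va_k^{-2}.
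$$
Integrating Lemma \ref{transport} in time, and using H\"older's inequality and (\ref{simon}), we obtain
$$
|m_k^1(\varphi)-m_k^0(\varphi)|\le C\Big(\va_k^{-1}\mathcal D_k(B_3)^{1/2}+\va_k^{-2}\mathcal D_k(B_3)\Big)\to0 .
$$
Thus $m_k^1\rightharpoonup m$ as well.

\medskip
\noindent{\bf Step 3}. {\it Recovery of the curvature at time $1$}.
Let $B$ be the tensor in (\ref{hutch}) for $V_{k,1}$. Regard $b_k=(B_{ajl}/\va_k)$, with $a\in\{1,2\}$ and $1\le j,l\le n$, as a function on $X$. By (\ref{contra}), it is locally bounded in $L^2(m_k^1)$, so $b_km_k^1\rightharpoonup bm$ for some $b\in L^2_\loc(m)$.

Insert $\phi=\varphi\circ\Phi_k$ in (\ref{hutch}), with $i=a$. Summing over $c\in\{1,2\}$ and $\gamma\in\{3,\dots,n\}$, we get
$$
\int\Big((\delta_{ac}+\va_kp_{ac})\partial_{y_c}\varphi+p_{a\gamma}\partial_{z_\gamma}\varphi+(b_k)_{ajl}\partial_{p_{jl}}\varphi+H^a\varphi\Big)dm_k^1=0 .
$$
The term with $H^a$ is $O(\va_k)$, again by (\ref{contra}). In the limit,
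\begin{equation}\label{jet}
\int\Big(\partial_{y_a}\varphi+p_{a\gamma}\partial_{z_\gamma}\varphi+b_{ajl}\partial_{p_{jl}}\varphi\Big)dm=0 .
\end{equation}

The functions $w_i$ are real analytic on $D$. So any two of them either are identical or agree only on a closed null set. Hence $m$-almost every point has a neighborhood $O\subset X$ in which $m$ is a positive integer multiple of the image of $dy$ under a single map $y\mapsto(y,w_i(y),p_i(y))$. For $\xi\in C_c^\infty(O)$, take
$$
\varphi=\xi\cdot\big(p_{jl}-(p_i)_{jl}(y)\big)
$$
in (\ref{jet}). The second factor vanishes on the support of $m$ in $O$, so derivatives of $\xi$ do not contribute. We find $\int\xi\,\big(b_{ajl}-\partial_{y_a}(p_i)_{jl}\big)dm=0$. Thus $b=Dp_i$ and $|b|^2=2|D^2w_i|^2$, $m$-almost everywhere in $O$.

Now let $\xi\in C_c(X)$, $0\le\xi\le1$. Since $2|A|^2=|B|^2\ge\va_k^2|b_k|^2$, (\ref{lsc}) gives
$$
\liminf_{k\to\infty}\va_k^{-2}\int(\xi\circ\Phi_k)\,\zeta|A|^2dV_{k,1}\ge\sum_{i\in I}\int_{D_0}\xi(y,w_i,p_i)\,\zeta(y,0)|D^2w_i|^2dy .
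$$
For different classes, the functions $\xi\circ\Phi_k$ have disjoint supports when $k$ is large. So we may sum over the classes and then let each $\xi$ increase to $1$. By (\ref{time0}),
$$
\liminf_{k\to\infty}\va_k^{-2}\int\zeta|A|^2dV_{k,1}\ge\lim_{k\to\infty}\va_k^{-2}\int\zeta|A|^2d\mu_{k,0}.
$$
This contradicts (\ref{contra}). \qed

\noindent{\bf Completion of the proof of Theorem \ref{main}.}
Put $\rho_k=(T-t_k)^{1/4}$ and
$$
g_{k,t}=\rho_k^{-1}f_{t_k+\rho_k^4t},\qquad0\le t<1 .
$$
Each $g_k$ is an approximate Willmore flow. Its limit at time $1$ is a dilation of $V_T$, and so has curvature energy $E(V_T)$. Let $d_k=\int_{t_k}^T\|\partial_tf\|_{L^2}^2dt$. By scaling, H\"older's inequality, (\ref{bound}) and (\ref{good}),
\begin{equation}\label{Dsmall}
\mathcal D_k(\R^n)\le(T-t_k)\|\tau(f_{t_k})\|_{L^2}^2+d_k+(\Lambda d_k)^{1/2}\to0 .
\end{equation}
In particular $\|\tau(g_{k,0})\|_{L^2}\to0$. Let $\sigma_k$ be the measure $|A|^2\mu$ of $g_{k,0}$, pushed forward to $\R^n$.

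We first select points $z_k^1,\dots,z_k^L$, with $L\ge0$ and mutual distances tending to infinity, such that along a subsequence the translates $\sigma_k(z_k^l+\cdot)$ converge to nonzero measures $\nu_l$, and
\begin{equation}\label{vanish}
\lim_{R\to\infty}\limsup_{k\to\infty}\ \sup\big\{\sigma_k(B_3(z)):\ |z-z_k^l|\ge R\hbox{ for all }l\big\}=0 .
\end{equation}
Indeed, if (\ref{vanish}) fails for the points chosen so far, a subsequence admits one more such point. By Lemma \ref{compact}, each $\nu_l$ has mass at least $\va_0$. So the selection stops after at most $\Lambda/\va_0$ steps.

Apply Lemma \ref{tree} to each sequence $g_{k,0}-z_k^l$, and undo the scaling. This gives a finite separated family of bubbles of $\{f_{t_k}\}$, with $r_k^j=O(\rho_k)$ and
\begin{equation}\label{mass}
\sum_{j=1}^JE(\omega_j)=\sum_{l=1}^L\nu_l(\R^n)\ge L\va_0 .
\end{equation}

Let $\eta>0$, and let $\va_1,C_1$ be given by Lemma \ref{compare}. By (\ref{vanish}) there is $R$ such that, for large $k$, the lemma applies to $g_k-z$ for every $z\in\Gamma$ at distance at least $R$ from all the $z_k^l$. Sum over these $z$. The balls $B_3(z)$ have bounded overlap, and the remaining translates of $\zeta$ are supported in $\bigcup_lB_{R+1}(z_k^l)$. Hence
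$$
E(f_{t_k})\le\sum_{l=1}^L\sigma_k\big(B_{R+1}(z_k^l)\big)+E(V_T)+C(n)\big(\eta\Lambda+C_1\mathcal D_k(\R^n)\big).
$$
Let $k\to\infty$ and then $\eta\to0$. By (\ref{Dsmall}) and (\ref{mass}),
\begin{equation}\label{upper}
\limsup_{k\to\infty}E(f_{t_k})\le E(V_T)+\sum_{j=1}^JE(\omega_j).
\end{equation}

Finally, pass to a subsequence with $x_k^j\to x^j$, and let $\varphi:\R^n\cup\{\infty\}\to[0,1]$ be continuous. Apply Lemma \ref{lower} (ii) with the weights $\varphi$ and $1-\varphi$, and with both choices of $q$. The four integrals on the left add up to $E(f_{t_k})$, and the four lower bounds add up to the right side of (\ref{upper}). So each integral converges to its lower bound. This proves (ii) and (iii). \qed

\noindent{\bf Proof of Theorem \ref{app}.}
By (\ref{flow}), $E(f_t)$ and $W(f_t)$ are nonincreasing, and $\int_0^T\|\tau\|^2_{L^2}dt<\infty$.

If $T<\infty$, then $f$ satisfies Definition \ref{def} with $h=0$. The identities follow from Theorem \ref{main}, applied to any sequence with (\ref{good}). We next use the lifespan theorem \cite[Theorem 1.2]{KS2}: there are $\va_*,c>0$, depending on $n$, such that $T-t\ge c\rho^4$ whenever $\int_{B_\rho(x)}|A|^2d\mu_t\le\va_*$ for all $x$. So some ball of radius $(2/c)^{1/4}$ has $\sigma_k$-measure greater than $\va_*$. This rules out $L=0$ in (\ref{vanish}), and (\ref{mass}) gives $\sum_jE(\omega_j)\ge\va_0$.

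If $T=\infty$, choose $t_k\uparrow\infty$ with $t_k\|\tau(f_{t_k})\|_{L^2}^2\to0$. Since $|\frac d{dt}\mu_t(\Sigma)|\le\|H\|_{L^2}\|\tau\|_{L^2}$, we have $\mu_t(\Sigma)\le C(1+\sqrt t)$. Take $x_k\in f_{t_k}(\Sigma)$. By (\ref{simon}), the immersions $t_k^{-1/4}(f_{t_k}-x_k)$ lie in a fixed ball, and their Willmore operators tend to $0$ in $L^2$. Lemma \ref{tree} gives the identity for $E$. The identity for $W$ then follows from Lemma \ref{lower} (i), applied with both choices of $q$. \qed

\end{document}
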